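\documentclass[12pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\pd}{\partial}
\newcommand{\rd}{\,\mathrm{d}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{A Large Data Liouville Theorem for the\\ Zakharov-Kuznetsov Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The soliton resolution conjecture predicts that the only parts of a nonlinear dispersive wave which remain localized for all time are solitary waves. For non-integrable equations of Korteweg-de Vries type, such Liouville theorems have been proved under the assumption that the solution is already close to a solitary wave. We remove this assumption for the Zakharov-Kuznetsov equation in two and three dimensions. We show that a nonzero finite energy solution, of any size, whose mass remains concentrated along a path moving to the right is exactly a ground state solitary wave. No symmetry, sign, spectral or genericity condition is imposed, and no numerical computation is used. For an arbitrary smooth nonlinearity, in any dimension $d\ge2$, we show that smooth solutions which are exponentially localized in a frame moving to the right at constant speed are stationary in that frame. This is false in dimension one. The proof exploits the fact that, for $d\ge 2$, radiating and evanescent linear waves of the same frequency are linked by analytic continuation.
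\end{abstract}

\section{Introduction}
\label{sec:intro}

Solutions of many nonlinear dispersive equations are expected to separate, for large times, into solitary waves and radiation \cite{Tao}. A proof of this must address two questions. The first is whether the part of the solution which does not disperse is compact modulo symmetries. The second, the question of rigidity, is whether such a compact solution must be a solitary wave, rather than a breather, a bound state of several waves, or some more complicated recurrent object. This paper concerns the second question.

Our setting is the Zakharov-Kuznetsov (ZK) equation
\begin{equation}
\label{eq:zk}
\pd_t u+\pd_1\bigl(\Delta u+u^2\bigr)=0,\qquad x=(x_1,x')\in\R\times\R^{d-1}.
\end{equation}
It was introduced in \cite{ZK} to describe ion-acoustic waves in a magnetized plasma, and it is the basic multi-dimensional counterpart of the Korteweg-de Vries (KdV) equation. Unlike KdV, it is not regarded as integrable. For $d=2,3$ it is globally well-posed in the energy space \cite{Fam,HK}, and it has a family of orbitally stable solitary waves travelling in the positive $x_1$ direction \cite{dB}.

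Rigidity for large solutions is known mainly where some special structure is available. Examples are complete integrability, as for KdV \cite{Fri} and the Benjamin-Ono equation \cite{GGM}, and the channels of energy for the radial critical wave equation \cite{DKM}. For non-integrable generalized KdV equations, Martel and Merle \cite{MM00,MM01} proved that an $L^2$-compact solution lying {\em close to a solitary wave} is a solitary wave. Their Liouville theorem was extended to ZK by C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} for $d=2$, and by Farah, Holmer, Roudenko and Yang \cite{FHRY} for $d=3$. These two papers are the closest predecessors of ours. Both are perturbative, and both rest on a spectral property of a virial operator which is verified numerically. For large solutions of ZK there are local decay results in regions away from the solitary waves \cite{MMPP}. To our knowledge, however, even time-periodic localized solutions moving to the right have not been excluded.

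We prove the Liouville theorem for \eqref{eq:zk}, with $d=2,3$, for solutions of arbitrary size. Virial identities at the level of the linearized equation play no role. The argument is best explained for a time-periodic solution, viewed in a moving frame. Each harmonic solves a constant coefficient equation with a localized source, and its far field is governed by the Fourier transform of that source on a complex level set of the dispersion relation. Real points of the level set correspond to radiation, and non-real points to exponentially decaying tails. In one dimension the level set consists of three unrelated points, and this leaves room for breathers. In higher dimensions the level set of a nonzero frequency is connected. Absence of radiation then forces the tails to vanish too, as far as the decay of the source allows us to continue analytically. Since the source decays faster than the solution, the argument can be repeated. It shows that the time-dependent part of the solution decays faster than any exponential, and must therefore be zero.

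Several ingredients are classical. The use of connected complex characteristic varieties to generalize Rellich's theorem appears in \cite{Tre,Hor}, and in \cite{KV} for periodic operators. The scheme of proving super-exponential decay and then applying unique continuation is that of Froese and Herbst \cite{FH}. The initial exponential decay comes from the monotonicity method of \cite{MM00,LM}, with the oblique weights of \cite{CMPS}. The coordinates which separate the symbol are those of \cite{GH}. Uniqueness theorems for ZK under stronger decay conditions, imposed at two times, can be found in \cite{BIM}. Our contribution is to carry out the continuation with only a finite gain in decay at each step, for arbitrary dependence on time, and to apply it to the nonlinear problem.

Section \ref{sec:model} collects the properties of the equation which we need. Section \ref{sec:linear} contains the analysis of the linear equation with a source, and is the heart of the paper. In Section \ref{sec:rigidity} we prove the main results, Theorems \ref{t:gen} and \ref{t:zk}, and give some consequences. Section \ref{sec:conc} summarizes what has been proved and what remains open. Apart from the facts about the ground state quoted in Section \ref{sec:model}, the reader needs only Fourier analysis and elementary complex analysis.

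\section{Model: Zakharov-Kuznetsov Equation}
\label{sec:model}

Here we fix the notion of solution and recall the solitary waves. Throughout this section $d\in\{2,3\}$. We write $e_1=(1,0,\dots,0)$, and $L^\infty X$ for the bounded functions of time with values in $X$.

By a {\em solution} of \eqref{eq:zk} we mean a real function $u\in L^\infty H^1$ which satisfies the equation in the sense of distributions. Then $\pd_tu\in L^\infty H^{-2}$ so that, by interpolation, $t\mapsto u(t)$ is uniformly continuous into $L^2$. The mass and energy are
$$M(u)=\int u^2\rd x,\qquad E(u)=\int\Bigl(\frac12|\nabla u|^2-\frac13u^3\Bigr)\rd x.$$
Let $Q$ be the positive radial $H^1$ solution of
\begin{equation}
\label{eq:Q}
\Delta Q-Q+Q^2=0,
\end{equation}
and set $Q_c(x)=cQ(\sqrt c\,x)$. The {\em solitary waves} are the solutions $Q_c(x-x_0-cte_1)$ with $c>0$ and $x_0\in\R^d$. The first part of the next proposition is from \cite{GNN,Kw}. The second is the variational characterization of the ground state in the mass-subcritical case \cite{CL,Wei83}, combined with the first.

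\begin{proposition}
\label{p:Q}
(i) Every positive classical solution of \eqref{eq:Q} which tends to zero at infinity is a translate of $Q$.
(ii) If $\varphi\in H^1$, $M(\varphi)=M(Q_c)$ and $E(\varphi)=E(Q_c)$, then $\varphi$ is a translate of $Q_c$.
\end{proposition}

We also need the local form of the conservation of mass.

\begin{proposition}
\label{p:mass}
If $u$ is a solution, and $\phi(t,x)$ is smooth and bounded together with its derivatives, then
\begin{equation}
\label{eq:mass}
\frac{\mathrm d}{\mathrm dt}\int u^2\phi=\int u^2(\pd_t\phi+\pd_1\Delta\phi)-\int\bigl(|\nabla u|^2\pd_1\phi+2\pd_1u\,\nabla u\cdot\nabla\phi\bigr)+\frac43\int u^3\pd_1\phi .
\end{equation}
In particular $M(u(t))$ is constant.
\end{proposition}

\begin{proof}
Apply a spatial mollifier $J$ to the equation, multiply by $2\phi Ju$ and integrate by parts. The linear part gives the quadratic terms in \eqref{eq:mass}, with $Ju$ in place of $u$, and these converge as $J\to I$. The nonlinear part gives $2\int\pd_1(\phi Ju)J(u^2)$. Since $u^2\in L^\infty L^2$, this converges to $2\int\pd_1(\phi u)u^2=\frac43\int u^3\pd_1\phi$.
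\end{proof}

\section{Linear Problem: Decay at Infinity}
\label{sec:linear}

In this section $d\ge2$ is arbitrary. We study the equation
\begin{equation}
\label{eq:lin}
\pd_tv+\pd_1(\Delta v-v+h)=0,\qquad (t,x)\in\R\times\R^d,
\end{equation}
which is the linear ZK equation with a source, written in a frame moving at unit speed. Subsection \ref{ssec:setup} introduces notation, and subsection \ref{ssec:cont} contains two lemmas on holomorphic functions. In subsection \ref{ssec:decay} we compare the decay of $v$ with that of $h$. In subsection \ref{ssec:uc} we prove unique continuation from infinity.

\subsection{Setup}
\label{ssec:setup}

Let $\cB$ be the space of smooth functions on $\R\times\R^d$ which are bounded together with all their derivatives. The natural way to measure distance for this problem is by the norm
$$|x|_*=\tfrac12|x_1|+\tfrac{\sqrt3}{2}|x'|=\max\bigl\{\theta\cdot x:\ |\theta|=1,\ |\theta_1|=\tfrac12\bigr\}.$$
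For $v\in\cB$ we define the {\em decay rate}
$$s(v)=\sup\Bigl\{s\ge0:\ \sup_{t,x}e^{s|x|_*}|v(t,x)|<\infty\Bigr\}\in[0,\infty].$$
Clearly $s(vw)\ge s(v)+s(w)$. By interpolation on unit balls, every derivative of $v$ has decay rate at least $s(v)$. Consider the tubes
$$T_s=\bigl\{\zeta\in\C^d:\ 2|\im\zeta_1|<s,\ \ 2|\im\zeta'|<\sqrt3\,s\bigr\}.$$
The Fourier transform $\hat v(t,\zeta)=\int v(t,x)e^{-i\zeta\cdot x}\rd x$ is holomorphic in $T_{s(v)}$. In every smaller tube it decreases faster than any power of $|\zeta|$, uniformly in $t$.

Equation \eqref{eq:lin} becomes the family of ordinary differential equations
\begin{equation}
\label{eq:ode}
\pd_t\hat v=ip(\zeta)\hat v+S,\qquad p(\zeta)=\zeta_1(\zeta\cdot\zeta+1),\qquad S=-i\zeta_1\hat h,
\end{equation}
where the dot product is bilinear. If $\im p(\zeta)\neq0$ then \eqref{eq:ode} has exactly one solution which is bounded on $\R$, namely
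\begin{equation}
\label{eq:A}
A(t,\zeta)=\int_{\mp\infty}^t e^{ip(\zeta)(t-t')}S(t',\zeta)\rd t'\qquad\text{for }\pm\im p(\zeta)>0.
\end{equation}
It satisfies
\begin{equation}
\label{eq:Abound}
|\im p(\zeta)|\,|A(t,\zeta)|\le\sup_{t'}|S(t',\zeta)|.
\end{equation}

Now let $v,h\in\cB$ satisfy \eqref{eq:lin}, with $s(v),s(h)>0$. Then $A(t,\cdot)$ is holomorphic in $T_{s(h)}$ away from the nowhere dense set $\{\im p=0\}$. We call a point of $T_{s(h)}$ {\em regular} if $A(0,\cdot)$ extends holomorphically to a neighbourhood of it. Solving \eqref{eq:ode} from time zero shows that every $A(t,\cdot)$ then extends to the same neighbourhood. All points of $T_{s(h)}\cap T_{s(v)}$ are regular, because $A=\hat v$ there.

\subsection{Analytic Continuation}
\label{ssec:cont}

The first lemma removes the singular factor from \eqref{eq:Abound} wherever $A$ is holomorphic. For a polynomial $q$ we write $\|q\|$ for the largest modulus of its coefficients.

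\begin{lemma}
\label{l:div}
Let $F$ be holomorphic in the ball $\{|z|<\delta\}\subset\C^n$. Let $q\ne0$ be a real polynomial of degree at most three in $(\re z,\im z)$. If $|qF|\le K$ in the ball, then $|F(0)|\le C(n,\delta)K/\|q\|$.
\end{lemma}

\begin{proof}
By the Remez inequality \cite{BG}, the subset of the ball on which $|q|\le\epsilon\|q\|$ has measure at most $C\epsilon^{1/3}$. Hence the mean of $\log|q|$ over the ball is at least $\log\|q\|-C$. Since $\log|F|$ is subharmonic, $\log|F(0)|$ is at most the mean of $\log K-\log|q|$.
\end{proof}

The second lemma says that regularity propagates along the level sets of $p$.

\begin{lemma}
\label{l:prop}
Consider a continuous path in $T_{s(h)}$ along which $p$ is equal to a real constant $\omega$, and $\nabla p\ne0$. If one point of the path is regular, then all of them are.
\end{lemma}

\begin{proof}
Near any point of the path choose holomorphic coordinates $(z,y)\in D\times B$ with $z=p-\omega$. Here $D$ is a disc centred at zero and $B$ is a ball in $\C^{d-1}$. Write $A_0=A(0,\cdot)$. By \eqref{eq:Abound} we may assume that $|A_0|\le C/|\im z|$ on $D\times B$. Since the path is connected, it suffices to show that if $(0,y_1)$ is regular for some $y_1\in B$, then $(0,y)$ is regular for every $y\in B$.

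Choose $\epsilon>0$ so small that $A_0$ extends holomorphically to a neighbourhood of $\{|z|\le\epsilon\}\times\{y_1\}$, and put $G=(z^2-\epsilon^2)A_0$. On the circle $|z|=\epsilon$ we have $|z^2-\epsilon^2|=2\epsilon|\im z|$, so $G$ is bounded there, uniformly in $y\in B$. The functions
$$y\mapsto\oint_{|z|=\epsilon}z^jG(z,y)\rd z,\qquad j=0,1,2,\dots,$$
are therefore holomorphic in $B$. They vanish near $y_1$, and hence everywhere.

It follows that, for each $y$, the restriction of $G(\cdot,y)$ to the circle is the boundary value of a bounded holomorphic function $\widetilde G(\cdot,y)$ in $\{|z|<\epsilon\}$. By Cauchy's formula $\widetilde G$ is jointly holomorphic. By Poisson's formula $\widetilde G(\cdot,y)$ is continuous up to the open upper and lower semicircles. Thus $\widetilde G-G$ is holomorphic in each half-disc and vanishes on its circular arc, and so it is zero. The function $\widetilde G/(z^2-\epsilon^2)$ is the required extension.
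\end{proof}

\subsection{Improvement of Decay}
\label{ssec:decay}

Stationary solutions of \eqref{eq:lin} are given by $v=(1-\Delta)^{-1}h$. In general they have decay rate one, however fast $h$ decays. The next result shows that this stationary tail is the only obstruction.

\begin{proposition}
\label{p:decay}
Let $d\ge2$, and let $v,h\in\cB$ satisfy \eqref{eq:lin} with $s(v),s(h)>0$.
\begin{itemize}
\item[(i)] We have $s(v)\ge\min\{1,s(h)\}$.
\item[(ii)] If $s(v)>1$, then $s(v)\ge s(h)$.
\item[(iii)] If $s(h)\ge2$, then $s(\pd_tv)\ge s(h)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\theta_\pm=(\frac12,\pm\frac{\sqrt3}{2},0,\dots,0)$ and write
$$\zeta=\xi\theta_++\eta\theta_-+(0,0,\mu),\qquad \xi,\eta\in\C,\quad\mu\in\C^{d-2}.$$
The variable $\mu$ is absent if $d=2$. In these coordinates
\begin{equation}
\label{eq:sym}
2p=\xi^3+\eta^3+(1+\mu\cdot\mu)(\xi+\eta).
\end{equation}
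For real $\mu$, the point $\zeta$ lies in $T_s$ if and only if $|\im(\xi+\eta)|<s$ and $|\im(\xi-\eta)|<s$. We work with the slices
$$Z_r=\bigl\{\zeta:\ \eta\text{ and }\mu\text{ are real},\ |\im\xi|<r\bigr\}\subset T_r .$$
On $Z_r$, with $\xi=k+ia$, we have
\begin{equation}
\label{eq:imp}
2\im p=a\bigl(1+3k^2+|\mu|^2-a^2\bigr),\qquad 2\pd_\eta p=1+3\eta^2+|\mu|^2>0.
\end{equation}

{\em Step 1: if $r\le s(h)$ and every point of $Z_r$ is regular, then $s(v)\ge r$.}
Let $0<r'<r$. For real $\eta$ and $\mu$, the function $\xi\mapsto A(t,\zeta)$ is holomorphic in $|\im\xi|<r$. We apply Lemma \ref{l:div} and \eqref{eq:Abound} on discs of a fixed radius in the variable $\xi$, with $q=\im p$. Wherever the disc is centred, the coefficient of $a^3$ in $q$ is $-\frac12$. Hence $A$ decreases faster than any power of $|\zeta|$ on the closure of $Z_{r'}$, uniformly in $t$.

We may therefore move the $\xi$ contour in the Fourier inversion formula to $\im\xi=\pm r'$, which gives $|v(t,x)|\le Ce^{-r'|\theta_+\cdot x|}$. The hypotheses of the proposition, and hence the proofs of regularity below, are invariant under rotations of $x'$. The same bound therefore holds for every unit vector $\theta$ with $|\theta_1|=\frac12$. Finitely many such vectors approximate $|x|_*$ to any desired relative accuracy, and so $s(v)\ge r$. This step is always understood with regularity holding on all the rotated slices.

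{\em Step 2: proof of (i).}
Real points are regular because $s(v)>0$. By \eqref{eq:imp}, $\im p\ne0$ when $0<|a|<1$. Thus Step 1 applies with $r=\min\{1,s(h)\}$.

{\em Step 3: proof of (ii).}
Let $\zeta\in Z_{s(h)}$ be a non-real point at which $p=\omega$ is real. Then
\begin{equation}
\label{eq:hyp}
a=\pm\sqrt{1+3k^2+|\mu|^2}.
\end{equation}
Contract $(k,\mu)$ linearly to zero, keeping the relation \eqref{eq:hyp}. Then $|a|$ does not increase, and $\xi^3+(1+|\mu|^2)\xi$ remains real. The map $\eta\mapsto\eta^3+(1+|\mu|^2)\eta$ is an increasing bijection of $\R$. So there is a unique real $\eta$, varying continuously, for which $p$ remains equal to $\omega$. This gives a path in $Z_{s(h)}$ to which Lemma \ref{l:prop} applies. It ends at the point
\begin{equation}
\label{eq:end}
\xi=\pm i,\qquad \mu=0,\qquad\eta=\eta_0,\qquad\text{where }\eta_0^3+\eta_0=2\omega.
\end{equation}
If $s(v)>1$, this point lies in $T_{s(v)}$ and is regular. Hence $\zeta$ is regular, and (ii) follows from Step 1.

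{\em Step 4: if $s(h)\ge2$ and $\omega\ne0$, then the point \eqref{eq:end} is regular.}
We join it to a real point within $T_2\cap\{p=\omega\}$. Keep $\mu=0$, and put $\alpha=\xi+\eta$ and $\beta=\xi-\eta$. By \eqref{eq:sym}, $8p=\alpha(\alpha^2+3\beta^2+4)$. The equation $p=\omega$ thus reads
$$3\beta^2=\frac{4\eta_0(\eta_0^2+1)}{\alpha}-\alpha^2-4=:X+iY.$$
Note that $\eta_0\ne0$. Take $\alpha=\eta_0+i\tau$, with $\tau$ running from $\pm1$ to $0$. Then
$$X=\frac{4\eta_0^2(\eta_0^2+1)}{\eta_0^2+\tau^2}-\eta_0^2+\tau^2-4,\qquad
Y=-\frac{4\eta_0\tau(\eta_0^2+1)}{\eta_0^2+\tau^2}-2\eta_0\tau .$$
We have $Y\ne0$ for $\tau\ne0$, and $X=3\eta_0^2$ for $\tau=0$. So there is a continuous nonvanishing branch $\beta(\tau)$ which starts at $\pm i-\eta_0$, and $\beta(0)$ is real. Along this path $8\pd_\beta p=6\alpha\beta\ne0$.

It remains to check that $|\im\beta|<2$. This holds initially. If $|\im\beta|=2$ at some point, then $Y^2=48(X+12)$ there. But $X\ge3\eta_0^2-4$ and $|Y|\le6|\eta_0|+2$, so that
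$$Y^2\le72\eta_0^2+8<48(3\eta_0^2+8)\le48(X+12).$$
The path therefore stays in $T_2$. It ends at a real point, and Lemma \ref{l:prop} applies.

{\em Step 5: proof of (iii).}
By Steps 3 and 4, every point of $Z_{s(h)}$ at which $p\ne0$ is regular. Let $\zeta_0\in Z_{s(h)}$ satisfy $p(\zeta_0)=0$. Since $\pd_\eta p\ne0$, we may use $z=p$ and $y=(\xi,\mu)$ as coordinates in a neighbourhood $D\times B$ of $\zeta_0=(0,y_0)$.

For small real $z\ne0$ the point $(z,y_0)$ has real $\eta$. It thus lies in $Z_{s(h)}$, and is regular. By Lemma \ref{l:prop}, $(z,y)$ is then regular for all $y\in B$. So $A(t,\cdot)$ is holomorphic near $\zeta_0$ except on $\{z=0\}$. For small $z\ne0$ apply Lemma \ref{l:div} to the function $z'\mapsto A(t,z+|z|z',y)$ on $|z'|<\frac12$, with $q=\im z+|z|\im z'$. This gives $|A|\le C/|z|$. Hence $pA$ has a removable singularity, and
$$\pd_tA=ipA+S$$
is holomorphic near $\zeta_0$. But $\pd_tA$ is the function \eqref{eq:A} associated with the pair $(\pd_tv,\pd_th)$, which also solves \eqref{eq:lin}. For this pair every point of $Z_{s(h)}$ is regular, and Step 1 gives (iii).
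\end{proof}

\subsection{Unique Continuation}
\label{ssec:uc}

\begin{proposition}
\label{p:uc}
Let $V,w\in\cB$, with $s(V)>0$ and $s(w)=\infty$. If
$$\pd_tw+\pd_1(\Delta w-w+Vw)=0$$
on $\R\times\R^d$, then $w=0$.
\end{proposition}

\begin{proof}
For $\lambda\ge1$ let $N$ be the supremum of $|\hat w(t,\zeta)|$ over $t\in\R$ and $\zeta\in\R^d+i\lambda e_1$. This is finite. Fix $\delta\in(0,1)$ such that the closed ball $\{|z|\le\delta\}\subset\C^d$ lies in $T_{s(V)}$. In what follows $\zeta=k+i\lambda e_1$ with $k$ real, and the constants are independent of $k$, $\lambda$ and $t$. For $|z|<\delta$,
$$\bigl|\widehat{Vw}(t,\zeta+z)\bigr|=(2\pi)^{-d}\Bigl|\int_{\R^d}\hat V(t,l+z)\,\hat w(t,\zeta-l)\rd l\Bigr|\le CN.$$
Put $q(z)=\im p(\zeta+z)$. Since $|\zeta_1|\ge1$, the bound \eqref{eq:Abound} gives
$$|q(z)\hat w(t,\zeta+z)|\le C|\zeta_1|N.$$

The linear terms of $q$ show that $|\nabla p(\zeta)|\le C\|q\|$. Moreover
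$$\nabla p(\zeta)=\bigl(3\zeta_1^2+|k'|^2+1,\ 2\zeta_1k'\bigr).$$
If $|k'|\le|\zeta_1|$ then the first component has modulus at least $|\zeta_1|^2$, and otherwise the second does. Lemma \ref{l:div} now gives $|\hat w(t,\zeta)|\le CN/|\zeta_1|$. Thus $N\le CN/\lambda$, and $N=0$ when $\lambda$ is large.
\end{proof}

\section{Rigidity}
\label{sec:rigidity}

We now turn to the nonlinear problem. Subsection \ref{ssec:gen} treats a general nonlinearity, for solutions which are assumed to be smooth and exponentially localized in a uniformly moving frame. In subsection \ref{ssec:zk} we show that, for the ZK equation, these properties follow from concentration of mass alone. Subsections \ref{ssec:ex} and \ref{ssec:linz} contain applications.

\subsection{Main Result: General Nonlinearity}
\label{ssec:gen}

\begin{assumption}
\label{a:gen}
The dimension is $d\ge2$, and $f\in C^\infty(\R)$ satisfies $f(0)=f'(0)=0$. The real function $u$ solves
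$$\pd_tu+\pd_1\bigl(\Delta u+f(u)\bigr)=0$$
on $\R\times\R^d$. For some $c>0$, the function $v(t,x)=u(t,x+cte_1)$ belongs to $\cB$ and has $s(v)>0$.
\end{assumption}

\begin{theorem}
\label{t:gen}
Let Assumption \ref{a:gen} hold. Then $v$ is independent of $t$, and $\Delta v-cv+f(v)=0$.
\end{theorem}

\begin{proof}
Rescaling $t$ and $x$, and replacing $f$ by $f/c$, we may assume that $c=1$. Then \eqref{eq:lin} holds with $h=f(v)$, and $s(h)\ge2s(v)$. Proposition \ref{p:decay}(i) gives $s(v)\ge\min\{1,2s(v)\}$, and so $s(v)\ge1$. Hence $s(h)\ge2$, and Proposition \ref{p:decay}(iii) shows that $w=\pd_tv$ has $s(w)\ge2$.

The function $w$ solves \eqref{eq:lin} with source $Vw$, where $V=f'(v)$ and $s(V)\ge1$. By Proposition \ref{p:decay}(ii),
$$s(w)\ge s(Vw)\ge s(w)+1.$$
Thus $s(w)=\infty$, and $w=0$ by Proposition \ref{p:uc}. Finally $\Delta v-v+f(v)$ is independent of $x_1$ and tends to zero at infinity, so it vanishes.
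\end{proof}

\begin{remark}
The restriction $d\ge2$ is necessary. For $d=1$ and $f(u)=u^3$ there are explicit breathers, see \cite{AM}. For suitable parameters they move to the right, and they are smooth, exponentially localized and periodic in the moving frame, but not stationary. The proof breaks down in Steps 3 and 4 of Proposition \ref{p:decay}, where the second variable $\eta$ is used to move along a level set.
\end{remark}

\subsection{Main Result: Zakharov-Kuznetsov Equation}
\label{ssec:zk}

The following assumption says that no mass is radiated, and that the solution travels to the right. It involves no smallness and no rate of decay, and the velocity is allowed to fluctuate.

\begin{assumption}
\label{a:zk}
The dimension is $d\in\{2,3\}$, and $u\in L^\infty(\R;H^1)$ is a nonzero solution of \eqref{eq:zk}. There are a path $\rho\colon\R\to\R^d$ and constants $\sigma,C_0>0$ such that
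\begin{gather}
\label{eq:cpt}
\lim_{R\to\infty}\ \sup_{t\in\R}\int_{|x-\rho(t)|>R}u(t,x)^2\rd x=0,\\
\label{eq:speed}
\rho_1(t)-\rho_1(t')\ge\sigma(t-t')-C_0\qquad\text{for all }t\ge t'.
\end{gather}
\end{assumption}

\begin{theorem}
\label{t:zk}
Let Assumption \ref{a:zk} hold. Then there are $c>0$ and $x_0\in\R^d$ such that
$$u(t,x)=Q_c(x-x_0-cte_1).$$
\end{theorem}

\begin{proof}
We verify Assumption \ref{a:gen} in three steps.

{\em Step 1: exponential decay.}
The map $t\mapsto u(t)$ is uniformly continuous into $L^2$, and the mass is a positive constant. By \eqref{eq:cpt} there are therefore $R,\tau>0$ such that the balls of radius $R$ about $\rho(t)$ and $\rho(t')$ intersect whenever $|t-t'|\le\tau$. Hence
\begin{equation}
\label{eq:lip}
|\rho(t)-\rho(t')|\le C(1+|t-t'|).
\end{equation}
It follows that every unit vector $\theta$ close enough to $e_1$ satisfies
$$\theta\cdot\bigl(\rho(t)-\rho(t')\bigr)\ge\tfrac\sigma2(t-t')-C\quad(t\ge t'),\qquad
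\theta_1|g|^2+2g_1\,\theta\cdot g\ge\tfrac12|g|^2\quad(g\in\R^d).$$

Let $\Phi(y)=(1+e^{-\kappa y})^{-1}$, where $\kappa=\sqrt{\sigma/8}$. Then $0<\Phi'\le\kappa e^{-\kappa|y|}$, $|\Phi''|\le\kappa\Phi'$ and $|\Phi'''|\le\kappa^2\Phi'$. Fix $t_0\in\R$ and $r>0$. For $t\le t_0$ we apply \eqref{eq:mass} with
$$\phi(t,x)=\Phi\Bigl(\theta\cdot\bigl(x-\rho(t_0)\bigr)-r+\tfrac\sigma4(t_0-t)\Bigr).$$
With $\Phi'$ evaluated at the same argument, this gives
$$\frac{\mathrm d}{\mathrm dt}\int u^2\phi\le-\int\Bigl(\frac12|\nabla u|^2+\frac\sigma8u^2\Bigr)\Phi'+\frac43\int|u|^3\Phi'.$$
By the embedding $H^1\subset L^4$, applied to $u\sqrt{\Phi'}$,
$$\int_{|x-\rho(t)|>R}|u|^3\Phi'\le C\|u\|_{L^2(|x-\rho(t)|>R)}\int\bigl(|\nabla u|^2+u^2\bigr)\Phi'.$$
Using \eqref{eq:cpt}, fix $R$ so large that this contribution is absorbed by the negative term. On $|x-\rho(t)|\le R$ the argument of $\Phi$ is at most $C-r-\frac\sigma4(t_0-t)$. Hence
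$$\frac{\mathrm d}{\mathrm dt}\int u^2\phi\le Ce^{-\kappa r-\kappa\sigma(t_0-t)/4}.$$
By \eqref{eq:cpt}, $\int u^2\phi\to0$ as $t\to-\infty$. Integrating up to $t_0$ we obtain
$$\int_{\theta\cdot(x-\rho(t_0))>r}u(t_0,x)^2\rd x\le Ce^{-\kappa r},$$
with $C$ independent of $t_0$ and $r$.

The solution $u(-t,-x)$, with path $-\rho(-t)$, also satisfies Assumption \ref{a:zk}. So the same bound holds with $-\theta$ in place of $\theta$. Using $d$ linearly independent vectors $\theta$, we find $\delta>0$ such that
\begin{equation}
\label{eq:exp}
\sup_t\int e^{2\delta|x-\rho(t)|}u(t,x)^2\rd x<\infty.
\end{equation}

{\em Step 2: uniform motion.}
By \eqref{eq:lip} and \eqref{eq:exp} we may test the equation against $1$ and $x$. This shows that $I=\int u\rd x$ is constant, and that
$$\frac{\mathrm d}{\mathrm dt}\int xu\rd x=M(u)\,e_1.$$
On the other hand \eqref{eq:exp} gives $\int xu\rd x=I\rho(t)+O(1)$. Since $M(u)$ is a positive constant, we deduce that $I\ne0$ and
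$$\rho(t)=cte_1+O(1),\qquad c=M(u)/I.$$
By \eqref{eq:speed}, $c\ge\sigma$. Replacing $u$ by $c^{-1}u(c^{-3/2}t,c^{-1/2}x)$, we may assume that $c=1$. Then $v(t,x)=u(t,x+te_1)$ solves \eqref{eq:lin} with $h=v^2$, and $e^{\delta|x|}v\in L^\infty L^2$ for some $\delta>0$.

{\em Step 3: smoothness.}
Let $\Gamma=\{a\in\R^d:\ |a|<1,\ |a'|<\sqrt3|a_1|\}$. For $a\in\Gamma$ there is $\gamma>0$ such that, for all real $k$,
\begin{equation}
\label{eq:par}
|\im p(k+ia)|=\bigl|a_1\bigl(1-|a|^2+|k|^2\bigr)+2k_1\,a\cdot k\bigr|\ge\gamma(1+|k|^2).
\end{equation}
Suppose that $e^{a\cdot x}v\in L^\infty L^2$ and $e^{a\cdot x}h\in L^\infty H^m$. Then $\hat v(t,k+ia)$ is given by \eqref{eq:A}. For $t>0$ we have
$$(1+|k|^2)^{15/16}e^{-\gamma t(1+|k|^2)}\le Ct^{-15/16}e^{-\gamma t/2},$$
and the right-hand side is integrable in $t$. By Plancherel's theorem,
\begin{equation}
\label{eq:gain}
\|e^{a\cdot x}v\|_{L^\infty H^{m+7/8}}\le C\|e^{a\cdot x}h\|_{L^\infty H^m}.
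\end{equation}

Now assume that $v\in L^\infty H^m$ for some $m\ge1$. As $d\le3$, the Sobolev product rule gives $h=v^2\in L^\infty H^{m-2/3}$. Also $e^{\pm\delta x_1}h$ is bounded in $L^1\subset H^{-2}$. By complex interpolation, $e^{\pm\epsilon x_1}h\in L^\infty H^{m-3/4}$ for some small $\epsilon>0$. Applying \eqref{eq:gain} with $a=\pm\epsilon e_1$ shows that $\cosh(\epsilon x_1)v$, and hence $v$, lies in $L^\infty H^{m+1/8}$.

By induction $v\in L^\infty H^m$ for every $m$. The equation then bounds all the time derivatives, so $v\in\cB$. Interpolation with the weighted $L^2$ bound gives $s(v)>0$.

{\em Conclusion.}
By Theorem \ref{t:gen}, $v$ is a time-independent solution of \eqref{eq:Q}. It is nonzero, and so $v=(1-\Delta)^{-1}v^2$ is positive. By Proposition \ref{p:Q}(i) it is a translate of $Q$.
\end{proof}

\begin{remark}
The quadratic nonlinearity enters in an essential way in Step 2. It makes the time derivative of $\int x_1u\rd x$ equal to the conserved mass, and this is what prevents the solution from wandering away from a straight line.
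\end{remark}

\subsection{Consequences: Breathers and Compact Orbits}
\label{ssec:ex}

In this subsection $d\in\{2,3\}$. We first note that there are no breathers, and no periodic bound states of several solitary waves, which travel to the right.

\begin{corollary}
\label{c:br}
Let $u$ be a nonzero solution of \eqref{eq:zk} on $\R$. Suppose that $u(t+T,x)=u(t,x-b)$ for some $T>0$ and some $b\in\R^d$ with $b_1>0$. Then $u$ is a solitary wave.
\end{corollary}

\begin{proof}
Take $\rho(t)=tb/T$. The map $t\mapsto u(t,\cdot+\rho(t))$ is periodic and continuous into $L^2$, so Assumption \ref{a:zk} holds.
\end{proof}

If the orbit is compact in the energy space, information in one direction of time is enough.

\begin{corollary}
\label{c:fw}
Let $u\in C([0,\infty);H^1)$ be a nonzero solution of \eqref{eq:zk} with constant energy. Suppose that $\{u(t,\cdot+\rho(t)):t\ge0\}$ is precompact in $H^1$, for a path $\rho$ which satisfies \eqref{eq:speed} for $t\ge t'\ge0$. Then $u$ is a solitary wave.
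\end{corollary}

\begin{proof}
The bound \eqref{eq:lip} holds for $t,t'\ge0$, with the same proof. Put $u_n(t,x)=u(n+t,\rho(n)+x)$. By the Arzel\`a-Ascoli theorem, a subsequence converges in $L^2$, locally uniformly in $t\in\R$, to a solution $u_\infty$. We may also assume that $u_n(0)$ converges in $H^1$, and that $\rho(n+j)-\rho(n)$ has a limit $\rho_\infty(j)$ for every integer $j$. Then $u_\infty$ satisfies Assumption \ref{a:zk} with the path $\rho_\infty(\lfloor t\rfloor)$. So it is a solitary wave, of some speed $c$.

Hence $u$ has the mass and energy of $Q_c$. By Proposition \ref{p:Q}(ii), $u(t)=Q_c(\cdot-y(t))$ for a continuous path $y$. Testing the equation against $x$, and using $\int Q_c^2=c\int Q_c$, gives $y'=ce_1$.
\end{proof}

\subsection{Consequences: Linearized Equation}
\label{ssec:linz}

The numerical input in \cite{CMPS,FHRY} is used to prove a Liouville property for the linearized flow. Our argument gives such a property with no spectral hypothesis.

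\begin{theorem}
\label{t:lin}
Let $d\ge2$, and let $V\in\cB$ be independent of $t$, with $s(V)\ge1$. Suppose that
$$\pd_tv=\pd_1(-\Delta+1-V)v$$
on $\R\times\R^d$, and that $e^{\delta|x_1|}v\in L^\infty L^2$ for some $\delta>0$. Then $v$ is independent of $t$, and $(-\Delta+1-V)v=0$.
\end{theorem}

\begin{proof}
Equation \eqref{eq:lin} holds with $h=Vv$, and $e^{\epsilon|x|}h\in L^\infty L^2$ for some $\epsilon>0$. By \eqref{eq:par}, the function $A(t,\cdot)$ is holomorphic where $\im\zeta$ is a small element of $\Gamma$. Its $L^2$ norm on the plane $\im\zeta=a$ is bounded uniformly in $t$, and locally uniformly in $a$. It agrees with $\hat v$ when $a$ is a small nonzero multiple of $e_1$.

The Paley-Wiener theorem, applied in each of the two convex components of $\Gamma$, now gives $e^{a\cdot x}v\in L^\infty L^2$ for all small $a\in\Gamma$. Thus $v$ decays exponentially in every direction. Repeated use of \eqref{eq:gain} shows that $v\in\cB$, and so $s(v)>0$.

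Since $s(h)\ge1+s(v)$, Proposition \ref{p:decay}(i) gives $s(v)\ge1$, and hence $s(h)\ge2$. The rest of the proof of Theorem \ref{t:gen} applies without change.
\end{proof}

\begin{remark}
The theorem applies to $V=mR^{m-1}$, where $R$ is the ground state of $\Delta R-R+R^m=0$, for every real power $m\ge2$ at which the ground state exists. In that case the kernel is spanned by $\pd_1R,\dots,\pd_dR$; see \cite{Wei85,Kw}. For comparison, the virial argument of \cite{CMPS} covers $d=2$ and powers $m$ close to $2$.
\end{remark}

\section{Conclusion}
\label{sec:conc}

We have established three rigidity statements:
\begin{itemize}
\item for the ZK equation in dimensions two and three, every nonzero $L^2$-compact solution moving to the right is a ground state solitary wave, whatever its size (Theorem \ref{t:zk}, with Corollaries \ref{c:br} and \ref{c:fw});
\item for every smooth nonlinearity and every $d\ge2$, a smooth solution which is exponentially localized in a frame moving to the right at constant speed is a travelling wave (Theorem \ref{t:gen});
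\item the Liouville property for the linearized flow holds without spectral assumptions (Theorem \ref{t:lin}).
\end{itemize}
These results identify the compact solutions which travel to the right. They do not prove soliton resolution itself, since we have not shown that a general solution splits into compact pieces and radiation.

\noindent The following problems remain open:
\begin{itemize}
\item to prove such a decomposition in the region $x_1>\delta t$;
\item to classify compact solutions which violate \eqref{eq:speed}, for which our argument gives no uniform exponential decay;
\item to extend Theorem \ref{t:zk} to other nonlinearities, where a substitute for Step 2 of its proof is needed;
\item to decide whether the same continuation argument shows that collisions of solitary waves are always inelastic.
\end{itemize}

\end{document}
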